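\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ntx}{\nabla_{\!t,x}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\uv}{\underline{v}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Quantitative bounds for the energy-supercritical NLW]{Quantitative bounds for the defocusing energy-supercritical wave equation in three space dimensions}
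\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve $u_{tt}-\Delta u+|u|^pu=0$ on $\R^3$, where $p>4$ is any real number; no symmetry is assumed. We prove that if the critical Sobolev norm of $u$ stays below $A$, then its scattering size is at most $\exp(CA^2\log A)$. Killip and Visan obtained an ineffective bound for even $p$. We also show that if $u$ blows up at time $T$, then the critical norm reaches $|\log(T-t)|^{1/2-o(1)}$ by time $t$. The exponent $1/2$ is that of discretely self-similar blowup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of the defocusing wave equation
\begin{equation}\label{nlw}
u_{tt}-\Delta u+F(u)=0,\qquad F(u)=|u|^pu,
\end{equation}
on $\R^3$. The exponent may be any real number $p>4$.

Write $u[t]=(u(t),u_t(t))$ and $\HH^s=\dot H^s\times\dot H^{s-1}$. The rescaling $u\mapsto\lambda^{2/p}u(\lambda t,\lambda x)$ takes solutions to solutions, and it preserves the $\HH^{s_c}$ norm of the data when $s_c=\frac32-\frac2p$. Since $s_c>1$, this \emph{critical norm} is not controlled by the energy.

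\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function $u$ that satisfies \eqref{nlw} in Duhamel form, has $u[\cdot]\in C(I;\HH^{s_c})$, and lies in $L^{2p}_{t,x}$ on compact subintervals of $I$. Its \emph{scattering size} is
$$
S_I(u):=\int_I\int_{\R^3}|u|^{2p}\,dx\,dt .
$$
\end{definition}

A maximal-lifespan solution of finite scattering size is global and scatters. Killip and Visan \cite[Theorem~1.3]{KV} proved that for even $p$, the scattering size is bounded by some function of $\sup_I\|u[t]\|_{\HH^{s_c}}$. Their proof is by compactness and says nothing about this function. Our main result gives an explicit bound, for all $p>4$.

\begin{theorem}[Spacetime bounds]\label{T:main}
Let $p>4$ and $A\geq2$. If $u$ is a solution on $I$ with $\sup_{t\in I}\|u[t]\|_{\HH^{s_c}}\leq A$, then
$$
S_I(u)\leq\exp\bigl(CA^2\log A\bigr),\qquad C=C(p).
$$
\end{theorem}

The power $A^2$ is best understood through the corresponding blowup rate.

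\begin{theorem}[Rate of blowup]\label{T:rate}
Let $p>4$ and let $u$ be a solution on $[t_-,T)$ whose maximal lifespan ends at $T<\infty$. Then for $t$ sufficiently close to $T$,
\begin{equation}\label{rate}
\sup_{t_-\leq s\leq t}\|u[s]\|_{\HH^{s_c}}\geq c(p)\Bigl(\frac{|\log(T-t)|}{\log|\log(T-t)|}\Bigr)^{1/2}.
\end{equation}
Suppose in addition that the blowup is of Type I, in the sense that
\begin{equation}\label{morrey}
\sup_{t,x,r}\ r^{\frac4p-1}\int_{B(x,r)}e[u](t,y)\,dy\leq M,\qquad e[u]:=\tfrac12|\ntx u|^2+\tfrac1{p+2}|u|^{p+2},
\end{equation}
for some $M<\infty$. Then $\|u[t]\|_{\HH^{s_c}}\geq c(u)|\log(T-t)|^{1/2}$ for every $t$ close to $T$.
\end{theorem}

At the price of a larger exponent, the a priori bound can be imposed in a weaker critical norm.

\begin{theorem}[A Lebesgue-space criterion]\label{T:leb}
Let $p>4$ and $A\geq2$. If $u$ is a solution on $I\ni t_0$ with $\|u[t_0]\|_{\HH^{s_c}}+\sup_{t\in I}\|\ntx u(t)\|_{L^{3p/(p+2)}}\leq A$, then $S_I(u)\leq\exp(A^{C})$, where $C=C(p)$.
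\end{theorem}

\begin{remarks}
1. Suppose that a blowup solution has bounded support and obeys $|\ntx^ku|\lesssim(T-t+|x|)^{-k-2/p}$ for $k\leq2$. This is the behaviour of a discretely self-similar singularity with a smooth profile. Then \eqref{morrey} holds, and a decomposition into dyadic annuli gives $\|u[t]\|^2_{\HH^{s_c}}\lesssim|\log(T-t)|$. Thus the exponent $\frac12$ in Theorem~\ref{T:rate} cannot be raised without excluding such solutions. We do not claim that they exist for \eqref{nlw}. Discretely self-similar blowup has been constructed for defocusing systems on $\R^3$ by Tao \cite{Tao:system}, and for the real scalar equation in higher dimensions by Cadiot, Ionescu, and Palasek \cite{CIP}.

2. One would like to remove the factor $\log A$ from Theorem~\ref{T:main} and the double logarithm from \eqref{rate}. We have not been able to do this without assuming \eqref{morrey}. We also do not know whether $S_I(u)$ can really be exponentially large in $A$.
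\end{remarks}

The first conditional scattering theorem for \eqref{nlw} is that of Kenig and Merle \cite{KM}, for radial solutions. Besides \cite{KV}, it was followed by results in higher dimensions \cite{Bulut,KV:radial} and for the radial focusing equation \cite{DKM}. In the radial case, Duyckaerts and Roy \cite{DR} showed that the critical norm of a non-scattering solution tends to infinity, and Duyckaerts and Yang \cite{DY} treated a different critical norm. All these papers argue by compactness and yield no rate. Blowup of real solutions is now known in every dimension $d\geq4$ for large odd nonlinearities, by work of Shao, Wei, and Zhang \cite{SWZ}.

Quantitative results of this kind are available for other equations. Merle and Rapha\"el \cite{MR} obtained a logarithmic rate for the radial focusing NLS, and Bulut \cite{Bulut:NLS} obtained explicit scattering bounds for the radial defocusing supercritical NLS. For the Navier--Stokes system, Tao \cite{Tao:NS} proved a triple-logarithmic rate, and Barker and Prange \cite{BP} proved a logarithmic rate under a Type I hypothesis. We borrow our overall plan from these last two papers: propagate concentration backwards in time to larger scales, and then add up the contributions of these scales to the critical norm at one time.

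\subsection{Outline of the proof}

We subtract from $u$ a perturbative solution $w$ with the same linear part and estimate $v=u-w$ pointwise. By the energy flux inequality, the distant past makes a small contribution to Duhamel's formula in $L^\infty$. This observation is taken from \cite[\S5]{KV} and \cite{Tao:crit}. It implies that near any point where $v$ is large there is a \emph{peak}, at which the evolution is genuinely nonlinear. Each peak is preceded by another, and the resulting chain is a time-like curve.

The first step is to show that a chain of length $R$ contains a peak of width at least $A^{-C}R$. For a straight chain, this would follow from the Morawetz inequality \cite{Morawetz}. In Section~\ref{S:curve} we prove a substitute that holds along any time-like curve. It rests on the principle, familiar from the work of Jones \cite{Jones}, that a Lipschitz curve is nearly straight at most scales. In Section~\ref{S:peaks} we deduce that peaks of all widths occur. Each of them contributes $A^{-C}$ to the critical norm, which is enough for Theorem~\ref{T:leb}.

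The exponent $2$ requires more: every block of $C\log A$ dyadic scales must contribute an \emph{absolute} amount. If some block does not, then on the corresponding region $u$ starts as a small smooth solution plus a remainder of small energy. The critical norm of the remainder may be large. Nevertheless, we show in Section~\ref{S:stab} that its energy stays small for a long time, which leaves no room for a peak. The splitting follows Bourgain \cite{Bourgain}, and the relative energy is the one used for weak-strong uniqueness, as in \cite{Struwe}. We control its growth with an interaction Morawetz inequality. Such inequalities originate in \cite{CKSTT}, and Dodson \cite{Dodson} used one for the energy-critical wave equation. Here we average over Lorentz frames, which makes the kernel smooth in spacetime and allows the terms without a sign to be absorbed.

The two steps are combined in Section~\ref{S:point}, and the theorems are deduced in Section~\ref{S:end}.

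\section{Notation and useful lemmas}

The letters $c,C$ and the constants implicit in $\lesssim$ depend only on $p$. We set
$$
\alpha=\tfrac2p,\qquad\beta=1-\tfrac4p,\qquad m=\tfrac{3p}{p+2},\qquad p_*=\tfrac{2p}{p+2},
$$
so that $1<\frac m2<p_*<2$. By Sobolev embedding, $\|u\|_{L^{3p/2}}\lesssim\|\ntx u\|_{L^m}\lesssim\|u[t]\|_{\HH^{s_c}}$. Points of spacetime are written $z=(t,x)$, with Euclidean norm $|z|$ and $\jb z=(1+|z|^2)^{1/2}$. We write $\Box=\partial_t^2-\Delta$ and $g=\operatorname{diag}(-1,1,1,1)$, and
$$
\KK(z,r)=\{(t',x'):|x'-x|\leq t-t'\leq r\}.
$$
The Littlewood--Paley projections are denoted $P_N$. Sums over $N$ and $D$ are dyadic.

A function given on a time interval is extended by zero outside it. Kirchhoff's formula expresses the retarded solution of $\Box\phi=f$ as
$$
\RR f(z)=\frac1{4\pi}\int_{\R^3}f(t-|y|,x+y)\,\frac{dy}{|y|}.
$$
The adjoint $\RR^*$ has $t+|y|$ in place of $t-|y|$. A subscript, as in $\RR_{\leq r}$ or $\RR_{(r,r']}$, restricts the range of $|y|$.

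\begin{lemma}[Strichartz estimates, \cite{GV}]
Let $2<a\leq\infty$, $2\leq b<\infty$, $\frac1a+\frac1b\leq\frac12$, and $s=\frac32-\frac1a-\frac3b$. Then
$$
\|\phi\|_{L^a_tL^b_x}+\|\phi[t]\|_{L^\infty_t\HH^s}\lesssim_{a,b}\|\phi[t_0]\|_{\HH^s}+\|\Box\phi\|_{L^1_t\dot H^{s-1}_x}.
$$
\end{lemma}

For $a\geq p-2$, let $X^a=L^a_tL^b_x$ with $\frac1a+\frac3b=\alpha$. As $p>4$, the lemma applies to these spaces with $s=s_c$. Note that $X^p=L^p_tL^{3p}_x$ and $X^{2p}=L^{2p}_{t,x}$.

\begin{lemma}[Integrals over cones]\label{L:kato}
We have
$$
\|\RR|w|^p\|_{L^\infty}+\|\RR^*|w|^p\|_{L^\infty}\lesssim\|\nabla w\|_{L^\infty_tL^m_x}^2\|w\|_{X^{p-2}}^{p-2}.
$$
\end{lemma}

\begin{proof}
Cauchy--Schwarz along rays gives $r^{-1}\int_{|y-x|=r}f^2\,dS\leq\|\nabla f\|_{L^2}^2$. Taking $f=|w|^{p/2}$ at each time bounds the left side by $\iint|w|^{p-2}|\nabla w|^2$. Now apply H\"older's inequality.
\end{proof}

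We will use the $TT^*$ argument in the form
\begin{equation}\label{TT}
\Bigl|\int h\;e^{\pm it|\nabla|}P_Nf\,dz\Bigr|^2\lesssim\|P_Nf\|_{L^2}^2\iint K_N(z-z')|h(z)||h(z')|\,dz\,dz',
\end{equation}
where $K_N(z):=N^3\jb{Nz}^{-1}\jb{N(|t|-|x|)}^{-2}$ is the usual majorant for the kernel of the propagator at frequency $N$.

The next two lemmas allow us to add up contributions from different scales. Fix a smooth $\chi:\R^3\to[0,1]$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$.

\begin{lemma}[Annuli]\label{L:annuli}
Let $r_0>0$, $\Theta\geq2$, and $\chi_j(x)=\chi(\frac{x}{r_0\Theta^{j+1}})-\chi(\frac x{r_0\Theta^j})$. For $0<s<\frac32$ we have $\sum_j\|\chi_jf\|_{\dot H^s}^2\lesssim_s\|f\|_{\dot H^s}^2$.
\end{lemma}

\begin{proof}
After averaging over signs, it suffices to bound multiplication by a finite sum $b=\sum\pm\chi_j$ on $\dot H^s$. We have $|\nabla^kb|\lesssim|x|^{-k}$ for $k\leq2$. By Schur's test, it is enough to show that
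$$
\|P_{N'}(bP_Nf)\|_{L^2}\lesssim\min\{1,(N/N')^{3/2}\}\|P_Nf\|_{L^2}.
$$
This is clear for $N'\leq N$. For $N'>N$, write $b=\chi(N'x)b+b'$. The first piece is acceptable by H\"older and Bernstein. For the second, Hardy and Bernstein give $\|\nabla^2(b'P_Nf)\|_{L^2}\lesssim(N')^{1/2}N^{3/2}\|P_Nf\|_{L^2}$.
\end{proof}

\begin{lemma}[Cubes]\label{L:cubes}
For $f\geq0$, we have $\sum_Q\bigl(|Q|^{-\beta/3}\int_Qf\bigr)^{p_*}\lesssim\|f\|_{L^{m/2}}^{p_*}$, where $Q$ runs over all dyadic cubes in $\R^3$.
\end{lemma}

\begin{proof}
Normalize $\|f\|_{L^{m/2}}=1$. Let $f_Q$ be the mean of $f$ on $Q$ and let $f^*$ be the dyadic maximal function. Since $1-\frac\beta3=\frac2m$, the sum equals $\int\sum_{Q\ni x}|Q|^{2p_*/m-1}f_Q^{p_*}\,dx$. As $f_Q\leq\min\{f^*(x),|Q|^{-2/m}\}$ and $p_*>\frac m2$, the integrand is $O(f^*(x)^{m/2})$. The maximal theorem finishes the proof.
\end{proof}

\section{NLW background}

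The following facts come from the Strichartz estimates by contraction mapping; see \cite{KM} and \cite[\S3]{KV}.

\begin{theorem}[Local theory]\label{T:local}
Data in $\HH^{s_c}$ determine a unique maximal-lifespan solution, which obeys finite speed of propagation. On compact subintervals of the lifespan, the solution depends continuously on the data in $C_t\HH^{s_c}\cap X^a$. The $X^p$ and $X^{2p}$ norms are infinite near a finite endpoint of the lifespan. If the data are small, then the solution is global and its $L^\infty_t\HH^{s_c}\cap X^a$ norms are bounded by a multiple of the norm of the data.
\end{theorem}

For $s\in[1,2]\cup\{3\}$ we have
\begin{equation}\label{chain}
\|F(u)\|_{\dot H^{s-1}}\lesssim\|u\|_{L^{3p}}^p\bigl\||\nabla|^{s-1}u\bigr\|_{L^6}\lesssim\|u\|_{L^{3p}}^p\|u\|_{\dot H^s},
\end{equation}
by the fractional chain rule \cite{CW} or, when $s=3$, by the Gagliardo--Nirenberg inequality. Hence
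\begin{equation}\label{gronwall}
\|u[t]\|_{\HH^s}\leq\|u[t_0]\|_{\HH^s}\exp\bigl(C\|u\|^p_{X^p([t_0,t])}\bigr).
\end{equation}
We call a solution \emph{regular} if $u[t]$ is compactly supported and lies in $H^4\times H^3$. If this holds at one time, then it holds at all times, and $u$ is $C^2$.

Integrating the local conservation of energy over a truncated cone gives
\begin{equation}\label{fsp}
\int_{B(x,r)}e[u](t)\,dy\leq\int_{B(x,r+|t-t'|)}e[u](t')\,dy.
\end{equation}
By H\"older's inequality, \eqref{morrey} holds with $M\lesssim\sup_t\|e[u](t)\|_{L^{m/2}}$. Moreover,
\begin{equation}\label{em}
\|e[u](t)\|_{L^{m/2}}\lesssim\|\ntx u(t)\|_{L^m}^2+\|\ntx u(t)\|_{L^m}^{p+2}.
\end{equation}
We always take $M\geq2$. Another application of H\"older shows that \eqref{morrey} implies
\begin{equation}\label{L2}
r^{-2}\int_{B(x,r)}u^2\,dy\lesssim Mr^\beta.
\end{equation}

\begin{lemma}[Energy flux]\label{L:flux}
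Let $\Phi_f(z,r)=\int_{|y|\leq r}|f(t-|y|,x+y)|^{p+2}\,dy$. For any function $f$,
\begin{equation}\label{fluxp}
\RR_{(r,r']}|f|^p(z)\lesssim\bigl(r^{-\beta}\Phi_f(z,r')\bigr)^{\frac p{p+2}}.
\end{equation}
If $u$ is a regular solution on $[t-r,t]$, then $\Phi_u(z,r)\lesssim\int_{B(x,r)}e[u](t-r)\,dy$. If $u$ is a regular solution obeying \eqref{morrey} on a compact interval, then on that interval
\begin{equation}\label{far}
\RR_{>r}|u|^{p+1}\lesssim Mr^{-\alpha}\qtq{and}\RR_{>r}|u|^{p+2}\lesssim Mr^{-2\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\Phi_u$ is the energy identity on $\KK(z,r)$. Under \eqref{morrey}, it gives $\Phi_u(z,r)\lesssim Mr^\beta$ for all $r$. For $0<k\leq p+2$, H\"older's inequality gives
$$
\RR_{(r,2r]}|f|^k(z)\lesssim r^{2-k\alpha}\bigl(r^{-\beta}\Phi_f(z,2r)\bigr)^{\frac k{p+2}}.
$$
The remaining claims follow by summing over dyadic shells.
\end{proof}

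\section{Energy cannot follow a time-like curve}\label{S:curve}

In this section we show that every time-like curve contains a point at which \eqref{morrey} improves by a power of the radius. It is essential that the constant depend only polynomially on how close the curve comes to the speed of light.

\begin{proposition}[Decay along a curve]\label{P:curve}
Let $u$ be a regular solution obeying \eqref{morrey} on an interval that contains $[0,R]$. Let $\Gamma\geq2$ and suppose that $x:[0,R]\to\R^3$ has Lipschitz constant at most $1-\Gamma^{-1}$. Then there is a point $z_*=(t_*,x(t_*))$ such that
\begin{equation}\label{curve}
\int_{|z-z_*|\leq s}e[u]\,dz\lesssim\Gamma^CM\Bigl(\frac sR\Bigr)^\alpha s^{1+\beta}\qtq{for all}s>0.
\end{equation}
\end{proposition}

We begin with a local form of the Morawetz inequality.

\begin{lemma}[Straight curves]\label{L:straight}
Let $u$ be a $C^2$ solution of \eqref{nlw} on $\Diamond=\{|t|+|x|\leq\frac12\}$. If $0<8r\leq\eps\leq\frac14$, then
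$$
\int_{|t|\leq\frac12-\eps}\int_{|x|\leq r}\bigl(e[u]+r^{-2}u^2\bigr)\,dx\,dt\lesssim\eps^{-3}r\int_\Diamond\bigl(e[u]+u^2\bigr)\,dz.
$$
\end{lemma}

\begin{proof}
Let $a=(r^2+|x|^2)^{1/2}$. Multiplying \eqref{nlw} by $\nabla a\cdot\nabla u+\frac12u\Delta a$ shows that
$$
a_{kl}u_ku_l+\tfrac p{2(p+2)}\Delta a\,|u|^{p+2}-\tfrac14\Delta^2a\,u^2
$$
is the spacetime divergence of a vector field of size $O(e[u]+u^2/|x|^2)$. We have $\nabla^2a\geq r^2a^{-3}$, $\Delta a\geq2/a$, and $-\Delta^2a=15r^4a^{-7}$. Integrate against a cutoff with gradient $O(\eps^{-1})$ that is supported in $\{|t|\leq\frac12-\frac\eps2,\ |x|\leq\frac\eps2\}$ and equals $1$ on $\{|t|\leq\frac12-\frac{3\eps}4,\ |x|\leq\frac\eps4\}$. By Hardy's inequality on $B(0,\frac\eps2)$,
$$
\int_{|t|\leq\frac12-\frac{3\eps}4}\int_{|x|\leq2r}\bigl(|\nabla u|^2+|u|^{p+2}+r^{-2}u^2\bigr)\lesssim\eps^{-3}r\int_\Diamond\bigl(e[u]+u^2\bigr).
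$$
To bound $u_t$, integrate $u_t^2=|\nabla u|^2+|u|^{p+2}+\frac12\Box(u^2)$ against a cutoff that is supported in this last cylinder and has second derivatives $O(r^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:curve}]
Let $\TT$ be the stress-energy tensor of $u$. For a future-directed unit time-like vector $\xi$, the energy density in the rest frame of $\xi$ is $\TT(\xi,\xi)$. If $\xi'$ is another such vector, then $\TT(\xi,\xi')\geq0$. With $\gamma=-g(\xi,\xi')$, the vector $2\gamma\xi-\xi'$ is again of this kind, and so
\begin{equation}\label{boost}
\TT(\xi',\xi')\leq4\gamma^2\,\TT(\xi,\xi).
\end{equation}

Given an interval $\sigma\subseteq[0,R]$, write the chord of the curve over $\sigma$ as $\tau\xi$, where $\tau=\tau(\sigma)$ is its proper time. Then $\Gamma^{-1}|\sigma|\leq\tau\leq|\sigma|$. Let $\Diamond(\sigma)$ be the intersection of the future of the initial point of the chord with the past of its final point. Define
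$$
\EE(\sigma)=\frac1\tau\int_{\Diamond(\sigma)}\bigl(\TT(\xi,\xi)+\tau^{-2}u^2\bigr)\,dz
\qtq{and}
\Psi(\sigma)=\Bigl(\frac{\tau}{|\sigma|}\Bigr)^{q}\EE(\sigma),
$$
where $q=5n^4\log n$ and $n=n(p)$ is a large integer. If $\sigma'\subseteq\sigma$, then $\Diamond(\sigma')\subseteq\Diamond(\sigma)$, and the two chords have $\gamma\leq\tau(\sigma)/\tau(\sigma')$. Hence \eqref{boost} gives
\begin{equation}\label{crude}
\EE(\sigma')\leq4\bigl(\tau(\sigma)/\tau(\sigma')\bigr)^3\EE(\sigma).
\end{equation}

Divide $\sigma$ into $n$ equal intervals $\sigma_i$. We claim that one of them obeys
\begin{equation}\label{child}
\Psi(\sigma_i)\lesssim n^{-1}(\log n)^4\,\Psi(\sigma),
\end{equation}
with a constant independent of $n$. Put $\lambda_i=n\tau(\sigma_i)/\tau(\sigma)$. The reverse triangle inequality gives $\sum\lambda_i\leq n$. If some $\lambda_i\leq1-n^{-4}$, then \eqref{crude} yields
$$
\Psi(\sigma_i)\leq4n^3\lambda_i^{q-3}\Psi(\sigma)\leq4n^{-1}\Psi(\sigma).
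$$

Suppose instead that every $\lambda_i>1-n^{-4}$. Then at least $n/(1+qn^{-4})\geq n/(6\log n)$ indices have $\lambda_i\leq1+\frac1q$. Apply a Lorentz transformation, a translation, and a rescaling so that $\Diamond(\sigma)=\Diamond$. The chords over the $\sigma_i$ become vectors $(t_i,y_i)$ with
$$
\sum t_i=1\qtq{and}(t_i^2-|y_i|^2)^{1/2}>(1-n^{-4})/n .
$$
It follows that $t_i\leq2/n$ and $|y_i|\leq n^{-2}$. Thus these chords have Lorentz factors at most $3$, and the sets $\Diamond(\sigma_i)$ lie in $\{|x|\leq3/n\}$. These sets have disjoint interiors. With $\eps=1/(36\log n)$, all but $3\eps n$ of them lie in $\{|t|\leq\frac12-\eps\}$. By \eqref{boost} and Lemma~\ref{L:straight}, the sum of $\EE(\sigma_i)$ over the latter indices is $O(\eps^{-3}\EE(\sigma))$. At least $n/(12\log n)$ of these indices also have $\lambda_i^q\leq3$, and one of them must obey \eqref{child}.

Let $\sigma'$ be concentric with this $\sigma_i$ and have length $(1-\frac1q)|\sigma_i|$. By \eqref{crude}, $\Psi(\sigma')\leq16\Psi(\sigma_i)$. We now fix $n$ so large that $\Psi(\sigma')\leq(|\sigma'|/|\sigma|)^{1-\alpha}\Psi(\sigma)$. Iterating from $\sigma^0=[0,R]$ produces nested intervals $\sigma^k$, whose lengths form a geometric progression, such that
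$$
\EE(\sigma^k)\leq\Gamma^q(|\sigma^k|/R)^{1-\alpha}\EE(\sigma^0)\lesssim\Gamma^{q+3}(|\sigma^k|/R)^{1-\alpha}MR^\beta .
$$
The last step uses \eqref{morrey}, \eqref{L2}, and \eqref{boost}.

Let $t_*$ be the common point of the $\sigma^k$. Its distance from the endpoints of $\sigma^k$ is at least $|\sigma^k|/(2qn)$, so $\Diamond(\sigma^k)$ contains the ball of radius $c|\sigma^k|/\Gamma$ about $z_*$. By \eqref{boost}, the integral of $e[u]$ over this ball is $O(\Gamma^2|\sigma^k|\EE(\sigma^k))$. As $1-\alpha=\alpha+\beta$, this proves \eqref{curve} for $s\leq cR/\Gamma$. For larger $s$, it follows from \eqref{morrey}.
\end{proof}

\section{Peaks occur at every scale}\label{S:peaks}

Solutions at the critical regularity need not be bounded. We therefore compare $u$ with a solution that carries the roughness of the data. Let $\kappa=\kappa(p)>0$ be a small constant, to be fixed in Lemma~\ref{L:peak}.

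\begin{definition}[Pairs]\label{D:pair}
Let $u$ be a solution on $[t_-,t_+]$, where $t_-\leq0<t_+$, and let $\ell$ be the free wave with $\ell[t_-]=u[t_-]$. Let $w$ be a solution on $J=[0,t_+]$ with $w[0]=\ell[0]$. We call $(u,w)$ an \emph{$M$-pair} if both solutions obey \eqref{morrey} on their intervals and
\begin{equation}\label{small}
\|\nabla w\|^2_{L^\infty_tL^m_x(J)}\|w\|^{p-2}_{X^{p-2}(J)}<\kappa .
\end{equation}
\end{definition}

This notion is invariant under scaling. Throughout this section, $(u,w)$ is an $M$-pair of regular solutions. On $J\times\R^3$ we have
\begin{equation}\label{v}
v:=u-w=-\RR\bigl(F(u)-F(w)\bigr).
\end{equation}
The amplitude of $v$ determines a length $\rho(z):=|v(z)|^{-p/2}$. Let $L=M^{C_1}$, where $C_1=C_1(p)$ is large.

\begin{definition}[Peaks]
A point $z=(t,x)\in J\times\R^3$ is a \emph{peak} if $t\geq2L\rho(z)$ and $|v|\leq2|v(z)|$ on $\KK(z,2L\rho(z))$.
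\end{definition}

Peaks are found by the usual doubling argument (cf.\ \cite{PQS}):
\begin{equation}\label{pick}
\text{if $t\geq3L\rho(z)$, then $\KK(z,3L\rho(z))$ contains a peak $z'$ with $\rho(z')\leq\rho(z)$.}
\end{equation}
Indeed, if $z$ is not a peak, then some $z'\in\KK(z,2L\rho(z))$ has $\rho(z')\leq\frac14\rho(z)$, and so $t'\geq3L\rho(z')$. We repeat this step. The process stops because $v$ is bounded.

\begin{lemma}[Properties of peaks]\label{L:peak}
There are $\delta=\delta(p)>0$ and $h=M^{-C}$ such that every peak $z=(t,x)$, with $\rho=\rho(z)$, obeys
\begin{gather}
\RR_{(\delta\rho,L\rho]}|u|^p(z)\gtrsim1,\label{p1}\\
\int_{B(x,L\rho)}e[u](t-L\rho)\,dy\gtrsim\rho^\beta,\label{p2}\\
|v(t-h\rho,x)|\geq\tfrac12|v(z)|.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. On $\KK(z,2L)$ we have $|v|\leq2$, and hence
$$
|F(u)-F(w)|\lesssim|w|^p+\min\{1,|u|^p\}.
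$$
By Lemma~\ref{L:kato} and \eqref{far}, at any point of $\KK(z,1)$ the regions $|y|\leq\delta$ and $|y|>L$ contribute $O(\kappa+\delta^2+ML^{-\alpha})$ to \eqref{v}. We choose $\kappa$, $\delta$, and $C_1$ so that this is at most $\frac1{10}$. Then
$$
\tfrac9{10}\leq\bigl|\RR_{(\delta,L]}(F(u)-F(w))(z)\bigr|\lesssim\kappa+\RR_{(\delta,L]}|u|^p(z).
$$
This proves \eqref{p1} when $\kappa$ is small, and \eqref{p2} follows by Lemma~\ref{L:flux}.

For \eqref{p3}, it suffices to show that $\RR_{(\delta,L]}F(u)$ changes by at most $\frac1{10}$ between $(t,x)$ and $(t-h,x)$; the same argument applies to $w$. Let $F_\lambda(u)=F(\max\{-\lambda,\min\{u,\lambda\}\})$. Since $|F(u)-F_\lambda(u)|\leq|u|^{p+2}/\lambda$, the bound \eqref{far} shows that replacing $F$ by $F_\lambda$ costs $O(M/\lambda)$. By Cauchy--Schwarz and \eqref{morrey}, the change in $\RR_{(\delta,L]}F_\lambda(u)$ is
$$
\lesssim\lambda^p\int_0^h\int_{|y|\leq L}|u_t(t-s-|y|,x+y)|\,\frac{dy\,ds}{|y|}\lesssim\lambda^p(hL)^{1/2}(ML^{1+\beta})^{1/2}.
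$$
Now take $\lambda$ to be a large multiple of $M$, and then $h=M^{-C}$.
\end{proof}

\begin{proposition}[Peaks of prescribed width]\label{P:peaks}
There is $L_*=M^C\geq2^{p/2}L$ with the following property. If $z_0=(t_0,x_0)\in J\times\R^3$ and $\rho(z_0)\leq r\leq t_0/L_*$, then $\KK(z_0,L_*r)$ contains a peak $z$ with $r\leq\rho(z)\leq2^{p/2}r$.
\end{proposition}

\begin{proof}
Suppose not. Put $L'=2^{2+p/2}L$ and assume $L_*\geq4L'$. By \eqref{pick}, there is a peak $z_1\in\KK(z_0,3Lr)$, and it has $\rho(z_1)<r$.

Let $z_k=(t_k,x_k)\in\KK(z_0,\frac12L_*r)$ be a peak with $\rho_k:=\rho(z_k)<r$. By \eqref{p3}, we may apply \eqref{pick} at $(t_k-h\rho_k,x_k)$. This produces a peak $z_{k+1}\in\KK(z_0,L_*r)$ with $\rho_{k+1}\leq2^{p/2}\rho_k$ and
$$
|x_k-x_{k+1}|+h\rho_k\leq t_k-t_{k+1}\leq L'\rho_k .
$$
By our supposition, $\rho_{k+1}<r$. As $v$ is bounded, the $\rho_k$ are bounded below, so the sequence leaves $\KK(z_0,\frac12L_*r)$ after finitely many steps.

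The polygon through these peaks has duration $R\geq\frac14L_*r$ and speed at most $1-\Gamma^{-1}$, where $\Gamma=L'/h$. Let $z_*$ be the point given by Proposition~\ref{P:curve}. It lies on some segment $[z_{k+1},z_k]$. By \eqref{p2} and \eqref{fsp}, the energy in $B(x_k,2L\rho_k)$ is $\gtrsim\rho_k^\beta$ at every time in $[t_k-L\rho_k,t_k]$. Thus \eqref{curve} with $s=10L'\rho_k$ gives
$$
\rho_k^{1+\beta}\lesssim M^C(\rho_k/R)^\alpha\rho_k^{1+\beta}\lesssim M^CL_*^{-\alpha}\rho_k^{1+\beta},
$$
where $C$ does not depend on $L_*$. This is false if $L_*$ is a large enough power of $M$.
\end{proof}

\section{Long-time stability in the energy norm}\label{S:stab}

Here we show that a small smooth solution is stable under perturbations of small energy. No critical norm of the perturbation enters, and the notation is independent of that in Section~\ref{S:peaks}. Let $s_1=\frac32-\frac1p$.

\begin{proposition}[Stability]\label{P:stab}
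There is $\eps_0=\eps_0(p)>0$ with the following property. Let $T\geq3$, let $u,w$ be regular solutions on a compact interval $I$ with $0\in I\subseteq[-T,T]$, and set $v=u-w$. Suppose that $\|w[0]\|_{\HH^{s_c}}\leq\eps_0$ and
$$
\|w[0]\|_{\HH^{s_1}\cap\HH^3}+\|v[0]\|_{\HH^0\cap\HH^1}+\|v(0)\|_{L^{p+2}}^{(p+2)/2}\leq\eta,\qtq{where}0<\eta^2\log T\leq\eps_0^2.
$$
Then $\Phi_v(z,r)\lesssim\eta^2$ for all $z$ and $r$.
\end{proposition}

The proof occupies the rest of this section. By time reversal, we need only treat positive times. The small data theory, \eqref{chain}, \eqref{gronwall}, and interpolation give
\begin{equation}\label{w1}
\|w\|_{X^a}+\|\ntx w\|_{L^\infty_tL^m_x}\lesssim\eps_0,\qquad
\|w[t]\|_{L^\infty_t\HH^s}+\|F(w)\|_{L^1_t\dot H^{s-1}_x}\lesssim\eta
\end{equation}
for $s_1\leq s\leq3$. By the Strichartz and Sobolev inequalities,
\begin{equation}\label{w2}
\|\ntx w\|_{L^6_{t,x}}+\|\nabla w\|_{X^p}\lesssim\eta\qtq{and}\|w\|_{L^\infty_{t,x}}+\|w\|_{L^p_tL^\infty_x}\lesssim1 .
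\end{equation}

We have $\Box v+\mathcal N=0$, where $\mathcal N=F(w+v)-F(w)$. Define
\begin{gather*}
V=\tfrac1{p+2}\bigl(|w+v|^{p+2}-|w|^{p+2}\bigr)-F(w)v,\qquad Z=\mathcal N-F'(w)v,\\
G=|v|^{p+2},\qquad e=\tfrac12|\ntx v|^2+V,\qquad\LL=\tfrac12v_t^2-\tfrac12|\nabla v|^2-V .
\end{gather*}
By Taylor's theorem, $V$ is comparable to $G+|w|^pv^2$, and $|Z|\lesssim|v|^{p+1}+|w|^{p-1}v^2$. Considering separately the cases $|w|\ll|v|$ and $|w|\gtrsim|v|$, we also find
\begin{equation}\label{lag}
\LL-\tfrac14\Box(v^2)=\tfrac12v\mathcal N-V\geq cG-C|w|^pv^2 .
\end{equation}
Let $i,j$ be spacetime indices, raised with $g$, and let $k,l$ be spatial indices. The tensor
$$
\TT^{ij}=\Pi^{ij}+g^{ij}\LL,\qquad\Pi^{ij}=\partial^iv\,\partial^jv,
$$
has $\TT^{00}=e$ and satisfies
\begin{equation}\label{div}
\partial_i\TT^{ij}=-Z\,\partial^jw .
\end{equation}

We argue by continuity. Let $\Sigma=[0,T_1]\times\R^3$, where $T_1\in I$, and assume that
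\begin{equation}\label{boot}
\int_\Sigma|Z||\ntx w|\,dz\leq\eta^2 .
\end{equation}
We will improve the right side to $\frac12\eta^2$. All the densities just defined are set to zero outside $\Sigma$. By the hypotheses and \eqref{div}, we have $\int e(t)\,dx\lesssim\eta^2$ on $[0,T_1]$. Therefore the measure
$$
d\nu=|Z||\ntx w|\,dz+e(0)\,\delta_{t=0}\,dx+e(T_1)\,\delta_{t=T_1}\,dx
$$
has mass $O(\eta^2)$, and the divergence of the truncated tensor $\TT$ is $O(\nu)$. For $z=(t,x)\in\Sigma$, let
$$
\omega(z)=\int_{\R^3}\frac{e(t,y)}{\jb{x-y}}\,dy+\int\frac{d\nu(z')}{\jb{z-z'}},\qquad
\mu(z)=\int\frac{e(z')}{\jb{z-z'}^4}\,dz'.
$$
The quantity that we must control is
$$
\II:=\int_\Sigma G\,\omega\,dz .
$$

The weight $\omega$ dominates all nearby energy fluxes. To state this precisely, let $\psi:\R^3\to[0,T_1]$ be $1$-Lipschitz and set $v_\psi(y)=v(\psi(y),y)$. The density of the energy flux through the graph of $\psi$ is
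$$
e_\psi(y):=(e+v_t\nabla v\cdot\nabla\psi)(\psi(y),y)\gtrsim|\nabla v_\psi|^2+|v_\psi|^{p+2}.
$$
Every time slice of $\Sigma$ is such a graph, and the part in $\Sigma$ of any forward or backward light cone is contained in one.

\begin{lemma}[Fluxes]\label{L:graph}
For all such $\psi$ and all $z\in\Sigma$,
$$
\int e_\psi\,dy\lesssim\eta^2\qtq{and}\int\frac{e_\psi(y)\,dy}{\jb{(\psi(y),y)-z}}\lesssim\omega(z).
$$
In particular, $\mu\lesssim\omega$.
\end{lemma}

\begin{proof}
Integrate the $j=0$ component of \eqref{div} between the graph and the slice through $z$, inside the double cone $\{|t'-t|+|y-x|\leq2D\}$. The lateral boundary terms have a favourable sign, so
$$
\int_{|(\psi(y),y)-z|\leq D}e_\psi\,dy\leq\int_{B(x,2D)}e(t)\,dy+\nu(\{|z'-z|\leq2D\}).
$$
Letting $D\to\infty$ gives the first claim. Dividing by $D$ and summing over $D\geq1$ gives the second. For the last claim, apply the second to time slices and use $\jb{z-z'}^{-3}\leq\jb{t-t'}^{-3}$.
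\end{proof}

\begin{lemma}[Interaction Morawetz inequality]\label{L:IM}
We have $\II\lesssim\eta^4\log T+\int_\Sigma v^2\mu\,dz$.
\end{lemma}

\begin{proof}
Fix an even $\varphi\in C^\infty_c(\R^4)$ with $\varphi\geq0$ everywhere and $\varphi\geq1$ on the unit ball. Denote convolution with $\varphi$ by a bar. The tensor $\bar\TT$ is smooth and compactly supported, its divergence is $O(\eta^2)$ in $L^1(\R^4)$, and $|\bar\TT^{0k}|\leq\bar\TT^{00}$. With $a(x)=|x|$, differentiate
$$
\iint a_k(x-y)\,\bar\TT^{0k}(t,x)\,\bar\TT^{00}(t,y)\,dx\,dy
$$
in $t$ and integrate over $\R$. This gives
\begin{equation}\label{IM1}
\iiint a_{kl}(x-y)\bigl[\bar\TT^{kl}(x)\bar\TT^{00}(y)-\bar\TT^{0k}(x)\bar\TT^{0l}(y)\bigr]\,dx\,dy\,dt=O(\eta^4).
\end{equation}
The same expression with $\bar\Pi$ in place of $\bar\TT$ is non-negative. Indeed, $\bar\Pi$ is a positive superposition of tensors $\xi\otimes\xi$. After symmetrizing in $x$ and $y$, a pair $\xi,\zeta$ contributes
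$$
\tfrac12a_{kl}(\xi^k\zeta^0-\xi^0\zeta^k)(\xi^l\zeta^0-\xi^0\zeta^l)\geq0 .
$$
The difference between the two integrands is $\Delta a\,\bar\LL(x)\bar\TT^{00}(y)-a_{kl}\bar\Pi^{kl}(x)\bar\LL(y)$. We exchange $x$ and $y$ in the second term and use $2\TT^{00}=\Pi^{00}+\Pi^{kk}+2V$. Then \eqref{IM1} yields $\int\bar\LL H_0\,dz\leq C\eta^4$, where
$$
H_0(t,x)=\int\Bigl(\bar\Pi^{00}+\frac{y_ky_l}{|y|^2}\bar\Pi^{kl}+2\bar V\Bigr)(t,x+y)\,\frac{dy}{|y|}.
$$

This argument applies equally in the Lorentz frame moving with velocity $\theta$, uniformly for $|\theta|\leq\frac12$. Write $\Pi[\xi]=(\xi\cdot\ntx v)^2$. In the original coordinates, the result is $\int\bar\LL H_\theta\,dz\leq C\eta^4$, where
$$
H_\theta(z)=\int\Bigl(\frac{\bar\Pi[(1,\theta)]}{1-|\theta|^2}+\frac{\bar\Pi[\zeta]}{g(\zeta,\zeta)}+2\bar V\Bigr)(z+\zeta)\sqrt{\frac{1-|\theta|^2}{g(\zeta,\zeta)}}\;dy,\qquad\zeta=(\theta\cdot y,y).
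$$
Average in $\theta$ against a smooth non-negative weight that is supported in $\{|\theta|<\frac12\}$ and positive on $\{|\theta|\leq\frac14\}$. Let $H$ be the convolution of this average with $\varphi$. Then
\begin{equation}\label{IM2}
\int_\Sigma\LL H\,dz\leq C\eta^4 .
\end{equation}

The average of $H_\theta$ is a spacetime convolution of $(\bar\Pi,\bar V)$ with a non-negative kernel. Its value at $(s,y)$ is $|y|^{-1}$ times an integral over the plane $\{\theta:\theta\cdot y=s\}$. Hence the kernel is homogeneous of degree $-2$, smooth away from the origin, and supported in $\{|s|\leq\frac12|y|\}$. When $|s|\leq\frac18|y|$, the vectors $(1,\theta)$ with $\theta\cdot y=s$ and $|\theta|\leq\frac14$ span the $g$-orthogonal complement of $(s,y)$. Together with $(s,y)$ they span $\R^4$, so the kernel is positive definite there. After convolution with $\varphi*\varphi$, we obtain
\begin{gather}
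|\ntx^jH(z)|\lesssim\int\frac{e(z')\,dz'}{\jb{z-z'}^{2+j}}\qquad(j=0,1,2),\label{Hup}\\
H(z)\gtrsim\iint_{|s|\leq\jb y/20}\frac{e(t+s,x+y)}{\jb y^2}\,ds\,dy .\label{Hlow}
\end{gather}

For $D\geq1$ and $|s|\leq D/50$, the local energy inequality gives
$$
\int_{D\leq|y|\leq2D}e(t,x+y)\,dy\leq\int_{\frac D2\leq|y|\leq3D}e(t+s,x+y)\,dy+\nu(\{|z'-z|\leq4D\}).
$$
This remains true when $t+s\notin[0,T_1]$, because of the boundary terms in $\nu$. The region $|y|\leq1$ is treated in the same way. Average in $s$, divide by $D$, and sum. By \eqref{Hlow}, the result is $\omega\lesssim H+\jb{\cdot}^{-1}*\nu$. Since $\int G(z)\jb{z-z'}^{-1}dz\lesssim\eta^2\log T$ for every $z'$, it follows from \eqref{lag} and \eqref{IM2} that
$$
\II\lesssim\eta^4\log T+\int_\Sigma|w|^pv^2H+\Bigl|\int_\Sigma\Box(v^2)H\Bigr| .
$$

Integrate by parts twice in the last term. By \eqref{Hup}, the interior contribution is $O(\int v^2\mu)$. For every $t$ and $z'$, Hardy's inequality gives
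\begin{align*}
\int\Bigl(\frac{|vv_t|}{\jb{z-z'}^2}+\frac{v^2}{\jb{z-z'}^3}\Bigr)dx&\lesssim\frac{\eta^2}{\jb{t-t'}},\\
\int\frac{|w|^pv^2}{\jb{z-z'}^2}\,dx&\lesssim\frac{\|w\|^p_{L^{3p}}\|v\|_{L^6}\|\nabla v\|_{L^2}}{\jb{t-t'}} .
\end{align*}
By \eqref{Hup} and \eqref{w1}, the boundary terms at $t=0,T_1$ and the term $\int|w|^pv^2H$ are therefore $O(\eta^4\log T)$.
\end{proof}

To absorb the error in Lemma~\ref{L:IM}, we use the positivity of $\RR$. Let $\uv=\min\{|v|,1\}$.

\begin{lemma}[Absorbing the error]\label{L:absorb}
We have $\II\lesssim\eta^4\log T$ and $\int_\Sigma\uv^6\,dz\lesssim\eta^2$.
\end{lemma}

\begin{proof}
Let $U=|w|^p+\uv^4$. All integrals and bounds in this proof are on $\Sigma$. We first claim that
\begin{equation}\label{U}
\RR U+\RR^*U\lesssim\eps_0\qtq{and}\int G\,\RR^*_{\leq1}U\lesssim\eta^2+\II .
\end{equation}
Given $z$, choose $\psi$ whose graph contains the part in $\Sigma$ of the forward (or backward) cone with vertex $z$. Lemma~\ref{L:graph} gives $\|v_\psi\|_{L^6}\lesssim\eta$ and
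$$
\|\nabla v_\psi\|^2_{L^2(B(x,D))}\lesssim\min\{\eta^2,D\omega(z)\}\qtq{for}D\geq1.
$$
Applying the Sobolev--Poincar\'e inequality on dyadic balls, we find
$$
\|v_\psi\|_{L^6(B(x,1))}\lesssim\sum_{D\geq1}D^{-1/2}\|\nabla v_\psi\|_{L^2(B(x,D))}\lesssim(\eta\,\omega(z))^{1/3}.
$$
As $\uv^4\leq|v|^3$, the region $|y|\leq1$ contributes $O(\min\{\eta^3,\eta\,\omega(z)\})$ to $\RR^*\uv^4(z)$ (or to $\RR\uv^4(z)$). By H\"older, each of the $O(\log T)$ remaining dyadic shells contributes $O(\eta^4)$. For the term $|w|^p$, we use Lemma~\ref{L:kato} and the bound $\int G\,\RR^*_{\leq1}|w|^p\lesssim\eta^2\|w\|^p_{L^p_tL^\infty_x}$. This proves \eqref{U}.

Next, let $\phi$ be the free wave with $\phi[0]=v[0]$. We claim that for $0<d\leq1$,
\begin{equation}\label{mu}
\RR^*\mu\lesssim\eta^2\log T,\qquad\RR^*_{\leq d}\,\mu\lesssim d^2\omega,\qquad\int\phi^2\mu\lesssim\eta^4\log T .
\end{equation}
The integral of $\jb{z-z'}^{-4}$ over any sphere in $x$ is $O(\jb{t-t'}^{-2})$. Hence the integral of $\mu(t)$ over any sphere is $O(\eta^2)$. Together with $\mu\lesssim\eta^2$, this gives the first bound. The second holds because $\mu\lesssim\omega$ and $\mu$ varies by a bounded factor on unit balls. The bound on spheres also gives
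$$
\int K_N(z-z')\mu(z')\,dz'\lesssim\eta^2N^2\int_{-T}^T\frac{ds}{\jb{Ns}}\lesssim\eta^2N\log(2+NT).
$$
By \eqref{TT}, Schur's test, and the hypothesis on $v[0]$, we get
$$
\|P_N\phi\|_{L^2(\mu\,dz)}\lesssim\eta^2\jb N^{-1}\bigl(N\log(2+NT)\bigr)^{1/2}.
$$
Summing in $N$ completes the proof of \eqref{mu}.

We now derive a pointwise bound. As $|w|\lesssim1$, we have $|\mathcal N|\lesssim U\uv+G$, and so
$$
\uv\lesssim|\phi|+\RR(U\uv)+\RR_{>d}G+\min\{1,\RR_{\leq d}G\}.
$$
By Cauchy--Schwarz and \eqref{U}, $(\RR(U\uv))^2\lesssim\eps_0\RR(U\uv^2)$. For the third term, write
$$
(\RR_{>d}G(z))^2=\frac1{2\pi}\int_{|y|>d}G(z_y)\,\RR_{>|y|}G(z)\,\frac{dy}{|y|},\qquad z_y:=(t-|y|,x+y).
$$
If $|y'|>|y|>d$, then $\jb{z_{y'}-z_y}\lesssim|y'|/d$. So Lemma~\ref{L:graph} gives $\RR_{>|y|}G(z)\lesssim d^{-1}\omega(z_y)$. Altogether,
\begin{equation}\label{ptw}
\uv^2\lesssim\phi^2+\eps_0\RR(U\uv^2)+d^{-1}\RR(G\omega)+\RR_{\leq d}G .
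\end{equation}

Let $Y=\int U\uv^2$. Both $Y$ and $\II$ are finite because the solutions are regular. Integrate \eqref{ptw} with $d=1$ against $U$. By H\"older and Strichartz,
$$
\int U\phi^2\leq\|w\|^p_{X^{2p}}\|\phi\|^2_{L^4_{t,x}}+Y^{2/3}\|\phi\|^2_{L^6_{t,x}}\lesssim\eta^2(1+Y^{2/3}).
$$
So \eqref{U} gives $Y\lesssim\eta^2(1+Y^{2/3})+\eps_0^2Y+\II$, and hence $Y\lesssim\eta^2+\II$. Integrating \eqref{ptw} against $\mu$ and using \eqref{mu}, we then obtain
$$
\int\uv^2\mu\lesssim\eta^4\log T+(\eps_0^2d^{-1}+d^2)\II .
$$
For $\lambda\geq1$ we have $v^2\leq\lambda^2\uv^2+\lambda^{-p}G$. As $\mu\lesssim\omega$, Lemma~\ref{L:IM} now gives
$$
\II\lesssim\lambda^2\eta^4\log T+\bigl(\lambda^{-p}+\lambda^2d^2+\lambda^2d^{-1}\eps_0^2\bigr)\II .
$$
Choose $\lambda$ large, then $d$ small, and then $\eps_0$ small. We obtain $\II\lesssim\eta^4\log T$, and so $\int\uv^6\leq Y\lesssim\eta^2$.
\end{proof}

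\begin{proof}[Proof of Proposition~\ref{P:stab}]
Decompose spacetime into the cones $|t'-t|=|x'-x|+b$, $b\in\R$, and apply Lemma~\ref{L:graph} on each. Since $\jb{Nz}^{-1}\leq\max\{1,N^{-1}\}\jb z^{-1}$, we find
$$
\int K_N(z-z')G(z')\,dz'\lesssim(N+N^2)\,\omega(z)\qtq{for}z\in\Sigma.
$$
By \eqref{TT}, every free wave $f$ therefore obeys
$$
\int G\,|\ntx f|\lesssim\II^{1/2}\sum_N(N^{1/2}+N)\|P_Nf[0]\|_{\HH^1}\lesssim\II^{1/2}\|f[0]\|_{\HH^{s_1}\cap\HH^3}.
$$
Duhamel's formula, \eqref{w1}, and Lemma~\ref{L:absorb} now give $\int G|\ntx w|\lesssim\eta\,\II^{1/2}\lesssim\eps_0\eta^2$. As $|Z|\lesssim|w|^{p-1}v^2+\uv^5+G$, we conclude that
\begin{align*}
\int_\Sigma|Z||\ntx w|&\lesssim\|\ntx w\|_{L^\infty_tL^m_x}\|w\|^{p-1}_{X^{p-1}}\|v\|^2_{L^\infty_tL^6_x}+\|\ntx w\|_{L^6_{t,x}}\|\uv\|^5_{L^6_{t,x}}+\eps_0\eta^2\\
&\lesssim\eps_0\eta^2+\eta^{8/3}.
\end{align*}
For small $\eps_0$ this improves \eqref{boot}, which thus holds with $T_1=\max I$. The proposition follows from the first estimate in Lemma~\ref{L:graph}.
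\end{proof}

\section{The pointwise bound}\label{S:point}

We can now prove the estimate on which all three theorems rest. The critical Sobolev norm enters it at only one time.

\begin{proposition}[Pointwise bound]\label{P:point}
Let $(u,w)$ be an $M$-pair and let $t_*\in J$. For $C=C(p)$ large, let $\Lambda$ be either
$$
\textup{(a)}\ \ M^{C(1+\|u[t_*]\|^2_{\HH^{s_c}})}\qquad\text{or}\qquad\textup{(b)}\ \ \exp\bigl[(M+\|e[u](t_*)\|_{L^{m/2}})^C\bigr].
$$
Then $\|u(t_0)-w(t_0)\|_{L^\infty}\leq(\Lambda/t_0)^\alpha$ for every positive $t_0\in J$ with $|t_0-t_*|\leq t_0/\Lambda$.
\end{proposition}

\begin{proof}
Approximate $u[t_-]$ by test functions. By Theorem~\ref{T:local}, this approximates $(u,w)$ by $2M$-pairs of regular solutions. The statement becomes weaker as $\Lambda$ increases, so we may assume that $u$ and $w$ are regular.

Put $r_0=t_0/\Lambda$ and suppose that $\rho(z_0)\leq r_0$ at some point $z_0=(t_0,x_0)$. We may take $x_0=0$. By Proposition~\ref{P:peaks}, for each $r\in[r_0,\Lambda r_0/L_*]$ there is a peak $z_r$ such that
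\begin{equation}\label{zr}
r\leq\rho(z_r)\leq2^{p/2}r,\qquad\KK(z_r,L\rho(z_r))\subseteq\{|t-t_*|\leq3L_*r,\ |x|\leq2L_*r\}.
\end{equation}

Consider first case (b). By \eqref{p2} and \eqref{fsp}, the energy of $u$ in $B(0,5L_*r)$ at time $t_*$ is $\gtrsim r^\beta$. So for each of these $r$, some dyadic cube $Q$ of side comparable to $L_*r$ has $|Q|^{-\beta/3}\int_Qe[u](t_*)\gtrsim L_*^{-\beta}$. Lemma~\ref{L:cubes} gives $\log(\Lambda/L_*)\lesssim(L_*\|e[u](t_*)\|_{L^{m/2}})^{p_*}$, which contradicts the choice of $\Lambda$.

We turn to case (a). Let $\eps=\eps(p)$ be small, and then let $\Theta$ be a power of $M$ so large that
\begin{equation}\label{Theta}
\Theta^{1/2}\geq10L_*\qtq{and}M\Theta^{-\beta/3}\leq\eps^2/\log\Theta .
\end{equation}
By Lemma~\ref{L:annuli}, there is $0\leq j\lesssim\eps^{-2}\|u[t_*]\|^2_{\HH^{s_c}}$ for which $f:=\chi_ju[t_*]$ obeys $\|f\|_{\HH^{s_c}}\leq\eps$. Set $R=\Theta^jr_0$. The numbers
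$$
b(r)=\sum_N\min\{Nr,(Nr)^{-1}\}^{\min\{\alpha,\beta\}}\|P_Nf\|^2_{\HH^{s_c}}
$$
have sum $O(\eps^2)$ over dyadic $r$. Hence there is a dyadic $r\in[\Theta^{1/3}R,\Theta^{1/2}R]$ with
\begin{equation}\label{env}
b(r)\lesssim\eps^2/\log\Theta .
\end{equation}
If $C$ is large, then $\Lambda\geq\Theta^{j+1}$, and so the peak $z_r$ exists. Rescale and translate so that $r=1$ and $t_*=0$. Then $R\leq\Theta^{-1/3}$ and $\Theta R\geq10L_*$. Let $T=3L_*$, and let $I$ be the part of the translated interval $J$ that lies in $[-T,T]$.

The global solution with data $f$ agrees with $u$ where $2R+|t|\leq|x|\leq\Theta R-|t|$. We glue the two along this region, keeping $u$ on the inside. The result is a regular solution $\tilde u$ on $I$ that equals $u$ on the set in \eqref{zr} and has
$$
\tilde u[0]=f+\chi(\cdot/R)u[0].
$$
Fix an even $\varphi_0\in C_c^\infty(\R^3)$ of integral one. Let $\tilde w$ be the global solution with data $\varphi_0*f$, and let $\tilde v=\tilde u-\tilde w$.

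We check the hypotheses of Proposition~\ref{P:stab}. Clearly $\|\tilde w[0]\|_{\HH^{s_c}}\lesssim\eps$. Note that $2(s_1-s_c)=\alpha$, that $2(s_c-1)=\beta$, and that $|1-\hat\varphi_0(\xi)|\lesssim\min\{1,|\xi|^2\}$. Thus \eqref{env} gives
$$
\|\varphi_0*f\|^2_{\HH^{s_1}\cap\HH^3}+\|f-\varphi_0*f\|^2_{\HH^0\cap\HH^1}\lesssim\eps^2/\log\Theta .
$$
The potential energy of $f-\varphi_0*f$ obeys the same bound, by the inequality $\|\cdot\|_{L^{p+2}}^{p+2}\leq\|\cdot\|_{L^6}^2\|\cdot\|_{L^{3p/2}}^p$. The remaining part of $\tilde v[0]$ is $\chi(\cdot/R)u[0]$. By \eqref{morrey}, \eqref{L2}, and \eqref{Theta}, its energy is $O(MR^\beta)=O(\eps^2/\log\Theta)$. As it is supported in $B(0,2)$, its $\HH^0$ norm is controlled by its $\HH^1$ norm.

So the hypotheses hold with $\eta^2=C\eps^2/\log\Theta$, because $T\leq\Theta$ and $\eps$ is small. Combining Proposition~\ref{P:stab} with \eqref{p1}, Lemma~\ref{L:kato}, and \eqref{fluxp}, we obtain
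$$
1\lesssim\RR|\tilde w|^p(z_r)+\RR_{(\delta,L_*]}|\tilde v|^p(z_r)\lesssim\eps^p+\eta^{p_*}\lesssim\eps .
$$
This is a contradiction when $\eps$ is small.
\end{proof}

\section{Spacetime bounds and the rate of blowup}\label{S:end}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:leb}]
By time reversal and monotone convergence, we may assume that $I$ is compact, with left endpoint $t_-$, and that $\|u[t_-]\|_{\HH^{s_c}}\leq A$. In both theorems, \eqref{em} gives $\|e[u](t)\|_{L^{m/2}}\lesssim A^{p+2}$ on $I$.

Let $\ell$ be the free wave with $\ell[t_-]=u[t_-]$. By the Strichartz estimates, $I$ can be split into at most $A^C$ intervals $J$ on which $\|\ell\|_{X^p\cap X^{p-2}}\leq c/A$. Fix one of them and translate its left endpoint to $0$. By \eqref{chain} and a continuity argument, the solution $w$ with $w[0]=\ell[0]$ exists on $J$ and obeys
\begin{equation}\label{wJ}
\|w\|_{X^p\cap X^{p-2}}\leq2c/A,\qquad\|w[t]\|_{L^\infty_t\HH^{s_c}}+\|w\|_{X^{2p}}\lesssim A .
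\end{equation}
As $p-2>2$, condition \eqref{small} holds when $c$ is small. Thus $(u,w)$ is an $M$-pair with $M\lesssim A^{p+2}$. Proposition~\ref{P:point} with $t_*=t_0=t$ gives $\|u(t)-w(t)\|_{L^\infty}\leq(\Lambda/t)^\alpha$ on $J$. Here $\Lambda=\exp(CA^2\log A)$ in the setting of Theorem~\ref{T:main}, and $\Lambda=\exp(A^C)$ in that of Theorem~\ref{T:leb}.

Let $Q$ be a dyadic cube of side $R$. Set
$$
\hat Q=([R,2R]\cap J)\times Q\qtq{and}E_Q=R^{-\beta}\int_{5Q}e[u](0)\,dx\lesssim M.
$$
We claim that
\begin{equation}\label{cube}
\int_{\hat Q}|u|^{2p}\lesssim\int_{\hat Q}|w|^{2p}+\Lambda^4M^3E_Q^{p_*}.
\end{equation}
By scaling, we may take $R=1$. Let $u_Q(t)$ be the mean of $u(t)$ over $Q$. On $\hat Q$,
$$
|u|^{2p}\lesssim|w|^{2p}+\min\{|u|,\Lambda^\alpha\}^{2p}\lesssim|w|^{2p}+|u_Q|^{2p}+\Lambda^4|u-u_Q|^6 .
$$
By \eqref{fsp}, H\"older, and the Sobolev--Poincar\'e inequality, $|u_Q|^{2p}\lesssim E_Q^{p_*}$ and $\int_Q|u-u_Q|^6\,dx\lesssim E_Q^3$. This proves \eqref{cube}.

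Summing over all dyadic cubes with Lemma~\ref{L:cubes}, we obtain $S_J(u)\leq A^C\Lambda^4$. Both theorems follow by summing over the intervals $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rate}]
Let $\ell$ be the free wave with $\ell[t_-]=u[t_-]$. Move the origin of time to a point of $(t_-,T)$ so close to $T$ that, as in \eqref{wJ}, the solution $w$ with $w[0]=\ell[0]$ exists on $[0,T]$ and obeys \eqref{small}.

Let $A(t)$ denote the left side of \eqref{rate}. By Theorems~\ref{T:main} and~\ref{T:local}, $A(t)\to\infty$ as $t\to T$. Given $t$ close to $T$, write $A=A(t)$ and let $t'\in(t,T)$ be the first time at which $\|u[t']\|_{\HH^{s_c}}=2A$. By \eqref{gronwall}, $\|u\|_{X^p([t,t'])}\gtrsim1$. The same is then true of $v=u-w$, because $\|w\|_{X^p([t,T])}\to0$. Up to time $t'$, the solutions form an $M$-pair with $M\lesssim A^{p+2}$. So Proposition~\ref{P:point}(a) gives
$$
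1\lesssim\int_t^{t'}\|v(s)\|_{L^\infty}^{p/2}\|v(s)\|_{L^{3p/2}}^{p/2}\,ds\lesssim\frac{T-t}{t}\exp(CA^2\log A).
$$
Hence $|\log(T-t)|\lesssim A^2\log A$ for $t$ close to $T$, which implies \eqref{rate}.

Now assume \eqref{morrey}. After enlarging $M$, the solutions form an $M$-pair up to every time $t_+<T$. Given $t_*\in(0,T)$, let $\Lambda$ be as in Proposition~\ref{P:point}(a), and suppose that $T-t_*\leq t_*/\Lambda$. That proposition then shows that $v$ is bounded on $[t_*,T)\times\R^3$. So the $X^p$ norm of $u$ is finite on $[t_*,T)\times B(0,R)$ for every $R$. For large $R$ it is also finite outside this ball, by finite speed of propagation and the small data theory. This contradicts Theorem~\ref{T:local}. Therefore
$$
C\bigl(1+\|u[t_*]\|^2_{\HH^{s_c}}\bigr)\log M\geq\log\frac{t_*}{T-t_*}\qtq{for all}t_*\in(0,T),
$$
which proves the last assertion.
\end{proof}

\end{document}
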